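\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\BN}{\mathbb N}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\BH}{\mathbb H}
\newcommand{\BE}{\mathbb E}
\newcommand{\BD}{\boldsymbol\Delta}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\ds}{\mathsf s}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Lob}{Lob}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{The 3d-index determines the hyperbolic volume}
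\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 3d-index of a cusped hyperbolic 3-manifold, a single power series with integer coefficients, determines the volume of the manifold. As a function of $\tau$, where $q=e^{-2\pi i/\tau}$, the index satisfies a linear difference equation whose coefficients are meromorphic in the cut plane. The coefficients of the equation of least order decay at $\tau=0$ exactly at the rate given by the volume. The values of the index at peripheral curves also determine the cusp shapes and the Neumann--Zagier potential. Near infinitely many roots of unity, the index grows at least at the rate of the volume.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

\subsection{The 3d-index and hyperbolic geometry}

This paper is about the geometric content of the 3d-index of Dimofte--Gaiotto--Gukov~\cite{DGG}, a $q$-series attached to an ideal triangulation of a 3-manifold with torus boundary. The index is a topological invariant of cusped hyperbolic 3-manifolds~\cite{GHRS,GK} and a generating series of normal surfaces~\cite{GHHR}. Garoufalidis--Yu~\cite{GY} showed that it is the value at the empty link of a map from the even skein module to $\BZ(\!(q^{1/2})\!)$.

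In physics the index is a partition function of complex Chern--Simons theory, so it ought to see the hyperbolic structure. This is expected to happen in two ways. First, its asymptotics near roots of unity should be governed by the volume. This volume conjecture was studied, in large part numerically, by Garoufalidis--Zagier~\cite{GZ}, Garoufalidis--Wheeler~\cite{GW1} and Hodgson--Kricker--Siejakowski~\cite{HKS}.

Second, the index should be a holomorphic quantum modular form. Its transformation under $\tau\mapsto-1/\tau$ should be described by state integrals, which extend from the upper half-plane $\BH$ to the cut plane $\BC'=\BC\setminus(-\infty,0]$; see~\cite{BDP,GZ,GW2}. This is the arithmetic side of the conjectural 3+1 dimensional theory discussed in~\cite{GY}. Relations of this kind have been proved by residue calculations for one-dimensional state integrals and for particular manifolds~\cite{GK0,GGM,GW2}. The state integrals themselves decay at the rate of the volume. This was conjectured by Andersen--Kashaev~\cite{AK} and has been proved in several settings by the saddle point method; see for instance~\cite{BGP,LMSWY}.

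As far as we know, it has remained open whether the 3d-index determines the volume. The difficulty is that every solution of the gluing equations, including the degenerate ones, may contribute to the asymptotics of the index, and these contributions might dominate or cancel the geometric one. We show that the index determines the volume of every cusped hyperbolic 3-manifold, by a method in which only the geometric solution appears.

\subsection{Our results}

Let $M$ be a connected, oriented hyperbolic 3-manifold of finite volume with $r\ge1$ cusps. Let $\T$ be a \emph{geometric} triangulation of $M$, that is, an ideal triangulation whose shapes in the complete structure all have positive imaginary part. Every $M$ has one, by a theorem of Ge~\cite[Thm.~1.1]{Ge}. We write $I^\gamma_\T(q)$ for the 3d-index with peripheral class $\gamma\in H_1(\partial M;\BZ)$, and $I_\T=I^0_\T$. By Garoufalidis--Kashaev~\cite[Cor.~1.3]{GK}, the index is the same for all triangulations with a strict angle structure, so it depends only on $M$; see Remark~\ref{rem.conv} for the conventions. Put
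\begin{equation}
F(\tau)=I_\T(q),\qquad q^{1/2}=e^{-\pi i/\tau},\qquad \tau\in\BH .
\end{equation}

\begin{theorem}\label{thm.1}
\textup{(a)} The function $F$ satisfies a difference equation
\begin{equation}\label{eq.diff}
F(\tau)=c_1(\tau)F(\tau+1)+\dots+c_m(\tau)F(\tau+m)
\end{equation}
whose coefficients are meromorphic on $\BC'$. The equation of least order $m$ is unique.

\textup{(b)} The coefficients of the equation of least order satisfy
\begin{equation}\label{eq.vol}
\lim_{\tau\to0^+}\pi\tau\,\log\max_{k}|c_k(\tau)|=-\Vol(M).
\end{equation}
\end{theorem}

The left-hand side of~\eqref{eq.vol} depends only on the series $I_\T(q)$. By the J{\o}rgensen--Thurston theorem~\cite{Th}, only finitely many hyperbolic 3-manifolds have a given volume. This gives the following.

\begin{corollary}
The 3d-index of a cusped hyperbolic 3-manifold determines its volume. Only finitely many such manifolds have a given 3d-index.
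\end{corollary}

The peripheral classes see more of the geometry. Choose an oriented basis $\mu_k,\lambda_k$ for the homology of each cusp, and let $u_k,v_k$ be the logarithmic holonomies of these curves. The deformations of the complete structure sweep out a germ of a complex submanifold $\mathcal X_M\subset\BC^{2r}$ at $(u,v)=0$.

\begin{theorem}\label{thm.2}
The collection $(I^\gamma_\T)_\gamma$ determines $\mathcal X_M$. In particular, it determines the cusp shapes, the Neumann--Zagier potential and, when $r=1$, the geometric component of the $\mathrm{PSL}_2(\BC)$ $A$-polynomial.
\end{theorem}

We also obtain the lower bound in the volume conjecture at infinitely many of the roots of unity $e^{-2\pi i/k}$.

\begin{theorem}\label{thm.3}
Let $m$ be the least order in Theorem~\ref{thm.1}. For every sufficiently small $\psi>0$, any $m$ consecutive positive integers contain an integer $k$ such that
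\begin{equation}
\limsup_{\tau\to0,\ \arg\tau=\psi}\ \frac{\pi\log|F(k+\tau)|}{\Re(1/\tau)}\ \ge\ \Vol(M).
\end{equation}
The unit circle is a natural boundary of $I_\T$.
\end{theorem}

The proof has three steps. We write $F$ as a finite sum of state integrals multiplied by periodic functions of $\tau$. We then let $\tau\to0$, so that $q$ tends to $0$ and not to $1$. In this limit $F\to1$, and on the imaginary axis this forces the contribution of the geometric saddle point to be nonzero. Finally, linear algebra over difference fields transfers this contribution to the coefficients $c_k$.

We close the introduction with two remarks on the scope of these results.

\begin{remark}\label{rem.conv}
The proofs use one geometric triangulation and no invariance property of the index. The invariant of~\cite{GHRS,GY} is defined by means of certain subdivisions of the Epstein--Penner decomposition. It agrees with ours whenever one of these has a strict angle structure, for instance when the decomposition is a triangulation. If $M$ has non-peripheral $\BZ/2$-homology, one may also sum over the larger lattice of all normal classes, as in~\cite[Rem.~5.6]{GY}. Theorem~\ref{thm.datum} below allows any lattice, so our results hold in both conventions.
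\end{remark}

\begin{remark}
We do not prove the full volume conjecture for the 3d-index. We obtain no matching upper bound in Theorem~\ref{thm.3}, and we do not show that $k=1$ is among the integers that it provides.
\end{remark}

\section{The 3d-index}

In this section we fix notation, following~\cite[Sec.~5]{GY}. We then state a general theorem that implies those of the introduction, and write the index as an integral over a torus.

\subsection{Definition of the 3d-index}\label{sub.def}

Write $p=q^{1/2}$ and $(x;q)_j=\prod_{i=0}^{j-1}(1-q^ix)$. The tetrahedron index and its symmetric form are
\[
I_\Delta(m,e)=\sum_{j\ge\max(0,-e)}\frac{(-1)^jq^{\frac12j(j+1)-(j+\frac12e)m}}{(q;q)_j(q;q)_{j+e}},
\qquad J_\Delta(a,b,c)=(-p)^{-b}I_\Delta(b-c,a-b).
\]
Let $\T$ have $N$ tetrahedra. A vector $S\in\BZ^{3N}$ has three coordinates for each tetrahedron, and $J(S)$ denotes the product of the $N$ corresponding values of $J_\Delta$.

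Let $E_i\in\BZ^{3N}$ be the exponent vectors of the edge equations. Let $\Delta_j$ be the vector that equals $(1,1,1)$ on the $j$-th tetrahedron and $0$ elsewhere. These span lattices $\BE$ and $\BD$. Let $C_{\mu_k},C_{\lambda_k}$ be the exponent vectors of the cusp equations, and define $C_\gamma$ by linearity. The linear function $\chi$ takes the values $-2,-1,0$ on $E_i,\Delta_j,C_\gamma$ respectively. Then
\begin{equation}\label{eq.index}
I^\gamma_\T(q)=\sum_{S\in(C_\gamma+\BE+\BD)/\BD}(-p)^{-\chi(S)}J(S).
\end{equation}
In the notation of~\cite{GY}, this is $I_\T(\hat m_\gamma^{-2})$.

Let $D$ be the matrix that acts on each triple by $(a,b,c)\mapsto(b-c,c-a,a-b)$, and put $\omega(S,S')=S\cdot DS'$. We use two facts that go back to Neumann--Zagier~\cite{NZ}; see~\cite[Sec.~5.2]{GY}.
\begin{itemize}
\item The pairings under $\omega$ of the vectors $E_i,\Delta_j,C_{\mu_k},C_{\lambda_k}$ all vanish, except for $\omega(C_{\lambda_k},C_{\mu_k})=-\omega(C_{\mu_k},C_{\lambda_k})=2$.
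\item These vectors span the space of real solutions $S$ of the equations $\omega(E_i,S)=0$.
\end{itemize}

\subsection{Angle data}

Let $\Lob(\theta)=-\int_{\pi/2}^\theta\log(2\sin\theta')\,d\theta'$ be the Lobachevsky function on $(0,\pi)$, continued analytically to $\BC\setminus\big((-\infty,0]\cup[\pi,\infty)\big)$. From now on the subscript $a$ runs over the $3N$ coordinates.

\begin{definition}
An \emph{angle datum} consists of a subgroup $\Lambda\subset\BZ^{3N}$ containing $\BD$ and a vector $\alpha\in(0,\pi)^{3N}$ such that
\begin{itemize}
\item[(i)] $\alpha\cdot\Delta_j=\pi$ for all $j$, and $\alpha\cdot S\in\pi\BQ$ for all $S\in\Lambda$;
\item[(ii)] the vector $(\log\sin\alpha_a)_a$ lies in $\Lambda\otimes\BR$.
\end{itemize}
Its volume and its index are
\begin{equation}\label{eq.F}
V=\sum_a\Lob(\alpha_a),\qquad
F(\tau)=\sum_{S\in\Lambda/\BD}(-p)^{\alpha\cdot S/\pi}J(S),
\end{equation}
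where $p=e^{-\pi i/\tau}$ and $(-p)^x=e^{-\pi ix(1+1/\tau)}$.
\end{definition}

\begin{theorem}\label{thm.datum}
The index of an angle datum satisfies an equation~\eqref{eq.diff} with coefficients meromorphic on $\BC'$, and the equation of least order is unique. For this equation there are $\psi_0>0$ and series $\hat c_k\in\BC(\!(\tau^{1/2})\!)$, not all zero, such that
\[
c_k(\tau)\sim e^{-V/(\pi\tau)}\,\hat c_k(\tau)
\qquad(\tau\to0,\ 0\le\arg\tau\le\psi_0).
\]
\end{theorem}

Here and below, $f\sim e^{-V/(\pi\tau)}\hat f$ means that $\hat f$ is the asymptotic expansion of $e^{V/(\pi\tau)}f$ to all orders, uniformly in the given sector.

We fix an angle datum until Section~\ref{sub.geom}. We also fix an isomorphism $\ell=(\ell_a)_a$ from $\BZ^n$ onto the lattice of integer vectors orthogonal to $\Lambda$ for the dot product, and extend it linearly to $\BC^n$. The three forms $\ell_a$ of each tetrahedron add up to zero. The letters $C$ and $\varepsilon$ denote positive constants that may change from line to line.

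\subsection{An integral over a torus}

Put
\[
G(z)=\frac{(-p/z;p)_\infty}{(z;p)_\infty},\qquad
\vartheta=\frac{(p;p)_\infty^2}{(p^2;p^2)_\infty}=\sum_{j\in\BZ}(-1)^jp^{j^2}.
\]
By~\cite[Thm.~2.5]{GK}, if $z_1z_2z_3=-p$ and $|z_1|,|z_2|,|z_3|<1$, then
\begin{equation}\label{eq.GK}
\sum_{S\in\BZ^3/\BZ(1,1,1)}J_\Delta(S)\,z^S=\vartheta\,G(z_1)G(z_2)G(z_3),
\end{equation}
and the sum converges absolutely.

Take the product of~\eqref{eq.GK} over the tetrahedra with $z_a=(-p)^{\alpha_a/\pi}w_a$. Average over the compact group of all $w\in(S^1)^{3N}$ such that $w^S=1$ for every $S\in\Lambda$. Exactly the terms with $S\in\Lambda$ survive, so the result is $F$, and the sum in~\eqref{eq.F} converges absolutely.

The vectors $e^{-i\alpha}w$ form a coset of this group. By condition (i), each of its finitely many components has the form $\exp\big(-2\pi i(\nu+\ell(\BR^n))\big)$ with $\nu\in\BQ^{3N}$. Hence $F$ is the average over the components of the functions
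\begin{equation}\label{eq.torus}
F^\nu(\tau)=\frac{\vartheta^N}{(2\pi\tau)^n}\int_{\Theta^n}\prod_aG(e^{-i\theta_a/\tau})\,dx,
\qquad\theta_a=\alpha_a+2\pi\tau\nu_a+\ell_a(x),
\end{equation}
where $\Theta$ is the segment from $0$ to $2\pi\tau$. The integrand has period $2\pi\tau$ in each $x_j$, and we are free to change $\nu$ by an integer vector.

Formula~\eqref{eq.torus} shows that $F$ is holomorphic on $\BH$. Since $|z_a|=|p|^{\alpha_a/\pi}$, both $z_a$ and $p/z_a$ tend to $0$ with $p$. Therefore
\begin{equation}\label{eq.one}
F(\tau)\to1\qquad\text{as $\tau\to0$ along any ray in $\BH$.}
\end{equation}

\section{State integrals}

In this section we attach state integrals to an angle datum and find their asymptotics. The integrand is built from the tetrahedral weight of Kashaev--Luo--Vartanov~\cite{KLV}. The idea of placing the contour at a critical point of the volume is familiar from~\cite{BGP}.

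\subsection{The double sine function}

For $\tau\in\BC'$ let $b=\sqrt\tau$, with $\Re b>0$. Let $S_b$ be the double sine function, and put $\ds(\theta)=S_b(\theta/\pi b)$. We recall its standard properties; see~\cite{Ru,Na}. It is the meromorphic continuation of
\begin{equation}\label{eq.sint}
\ds\Big(\theta+\frac{\pi\tau}2\Big)=\exp\Big(\frac14\int_{b^{-1}\BR}
\frac{\sinh((1-2\theta/\pi)v)}{v\,\sinh v\,\sinh\tau v}\,dv\Big),
\end{equation}
where the contour avoids the origin. Its poles lie in $-\pi\BN-\pi\tau\BN$, where $\BN=\{0,1,\dots\}$, and
\begin{equation}\label{eq.sfun}
\ds(\theta+\pi\tau)=2\sin\theta\;\ds(\theta),\qquad
\ds(\theta)\,\ds(\pi+\pi\tau-\theta)=1 .
\end{equation}
For $\tau\in\BH$ put $t=e^{2\pi i\tau}$, and recall that $q=e^{-2\pi i/\tau}$. Then
\begin{equation}\label{eq.sprod}
\ds(\theta)=e^{-\frac{\pi i}2B_\tau(\theta)}\frac{(qe^{2i\theta/\tau};q)_\infty}{(e^{2i\theta};t)_\infty},
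\qquad
B_\tau(\theta)=\frac{\theta^2}{\pi^2\tau}-\frac{(1+\tau)\theta}{\pi\tau}+\frac{1+3\tau+\tau^2}{6\tau}.
\end{equation}

In all estimates below we assume that $\psi=\arg\tau$ lies in $[0,\pi/2]$, and we put $\zeta=ie^{i\psi/2}$. Note that $\Im\zeta>0$.

\begin{lemma}\label{lem.s}
Let $\delta>0$. Uniformly for $\theta\in[\delta,\pi-\delta]+\zeta\BR$ and small $\tau$, we have
\[
\log\ds\Big(\theta+\frac{\pi\tau}2\Big)=-\frac{\Lob(\theta)}{\pi\tau}+O\big(|\tau|(1+|\theta|)\big).
\]
For bounded $\theta$, the error has a uniform asymptotic expansion in powers of $\tau$, whose coefficients are holomorphic in $\theta$ and independent of $\psi$.
\end{lemma}

\begin{proof}
On the line $b^{-1}\BR$ the number $\zeta v$ is imaginary. Hence
\[
\Big|\frac{\sinh((1-2\theta/\pi)v)}{\sinh v}\Big|\le C(1+|\theta|)e^{-\varepsilon|v|}.
\]
The number $\tau v$ lies within an angle $\pi/4$ of the real axis. In that region $1/\sinh\tau v$ differs from each truncation of its Laurent series by at most a constant times the first omitted term. Inserting this series in~\eqref{eq.sint} gives the estimate and the expansion, with a leading term $f(\theta)/\tau$. For real $\theta$ the contour in each coefficient can be rotated to $\BR$, so the coefficients do not depend on $\psi$. Finally $f(\pi/2)=0$, and~\eqref{eq.sfun} gives $\pi f'(\theta)=\log(2\sin\theta)$.
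\end{proof}

\subsection{The potential}

For $s\in\BR^n$ write $|s|=\max_j|s_j|$. Define
\[
W(x)=\sum_a\Lob(\alpha_a+\ell_a(x)),\qquad
\varphi_\psi(s)=\Re\big(e^{-i\psi}(W(\zeta s)-V)\big).
\]

\begin{lemma}\label{lem.pos}
There are $\rho_0,\psi_0,\varepsilon>0$ such that
\begin{itemize}
\item[(a)] $\varphi_\psi(s)\ge\varepsilon|s|^2$ for $|s|\le\rho_0$ and $0\le\psi\le\pi/2$;
\item[(b)] $\varphi_\psi(s)\ge\varepsilon|s|$ for $|s|\ge\rho_0$ and $0\le\psi\le\psi_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Condition (ii) says that $dW(0)=0$. Thus
\begin{equation}\label{eq.hess}
W(x)=V-\tfrac12H(x)+O(|x|^3),\qquad H(x)=\sum_a\cot\alpha_a\;\ell_a(x)^2 .
\end{equation}
Consider one tetrahedron, with angles $\alpha_1,\alpha_2,\alpha_3$, and the plane $w_1+w_2+w_3=0$. In the coordinates $w_1,w_2$, the form $\sum\cot\alpha_j\,w_j^2$ has determinant $1$ and positive diagonal entries. So $H$ is positive definite on $\BR^n$. Since $\zeta^2=-e^{i\psi}$, we get $\varphi_\psi(s)=\frac12H(s)+O(|s|^3)$. This proves (a).

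For $\pm\Im\theta\ge0$ we have $2\sin\theta=e^{\mp i(\theta-\pi/2)}(1-e^{\pm2i\theta})$. Hence $\Lob(\theta)=\pm\frac i2(\theta-\frac\pi2)^2+O(1)$, and
\[
\varphi_\psi(s)=\cos\frac\psi2\,\sum_a\Big(\frac\pi2-\alpha_a\Big)|\ell_a(s)|+O(1)
\]
uniformly in $\psi$. In a tetrahedron, label the values $w_j$ of the three forms so that $|w_1|=|w_2|+|w_3|$. Its contribution to the sum is then $\alpha_3|w_2|+\alpha_2|w_3|$. Therefore
\begin{equation}\label{eq.lin}
\sum_a\Big(\frac\pi2-\alpha_a\Big)|\ell_a(s)|\ge\varepsilon|s|,
\end{equation}
and (b) holds for large $|s|$.

By compactness, it remains to show that $\varphi_0(s)>0$ for $s\ne0$. We do this one tetrahedron at a time. Put $\theta_j=\alpha_j+iw_j$. We have just seen that $\Re\sum_j\Lob(\theta_j)$ tends to $+\infty$ at infinity in the plane $\sum w_j=0$. At a critical point, the three numbers $\sin\theta_j$ have the same argument. Since $\sum\theta_j=\pi$, we have
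\[
\cos\theta_1=\frac{\sin^2\theta_2+\sin^2\theta_3-\sin^2\theta_1}{2\sin\theta_2\sin\theta_3},
\]
so $\cos\theta_1$ is real there. This forces $w_1=0$, and likewise $w_2=w_3=0$. Hence the minimum is attained only at $w=0$.
\end{proof}

\subsection{Asymptotics and continuation}

For $\nu\in\BQ^{3N}$ put
\[
\Sigma_\nu(x)=\prod_a\ds\big(\alpha_a+2\pi\tau\nu_a+\ell_a(x)\big).
\]
On the strips of Lemma~\ref{lem.s} we have $\Lob'(\theta)=O(1+|\theta|)$. So for fixed $\nu$ and small $\tau$, that lemma shows that $\Sigma_\nu$ is holomorphic on $\zeta\BR^n+\Theta^n$ and that
\begin{equation}\label{eq.bound}
|\Sigma_\nu(\zeta s+x')|\le\big|e^{-V/(\pi\tau)}\big|\,
\exp\Big(-\frac{\varphi_\psi(s)}{\pi|\tau|}+C(1+|s|)\Big),
\qquad s\in\BR^n,\ x'\in\Theta^n.
\end{equation}

For $0<\rho\le\infty$ let $\Gamma_\rho$ be the segment from $-\rho\zeta$ to $\rho\zeta$. For $k\in\BZ^n$ define
\begin{equation}
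Z^\rho_{\nu,k}(\tau)=\tau^{N/2-n}\int_{\Gamma_\rho^n}\Sigma_\nu(x)\,e^{2ik\cdot x}\,dx,
\qquad Z_{\nu,k}=Z^\infty_{\nu,k}.
\end{equation}

\begin{proposition}\label{prop.asy}
There is a series $\hat Z_{\nu,k}\in\BC(\!(\tau^{1/2})\!)$ such that, as $\tau\to0$,
\begin{align*}
Z^{\rho_0}_{\nu,k}&\sim e^{-V/(\pi\tau)}\hat Z_{\nu,k}\qquad(0\le\psi\le\pi/2),\\
Z_{\nu,k}&\sim e^{-V/(\pi\tau)}\hat Z_{\nu,k}\qquad(0\le\psi\le\psi_0).
\end{align*}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem.s}, the integrand on $\Gamma_{\rho_0}^n$ is $e^{-W(x)/(\pi\tau)}$ times a function that has an expansion in powers of $\tau$ with holomorphic coefficients. By Lemma~\ref{lem.pos}(a), Laplace's method applies. After the substitution $x=i\sqrt\tau\,s$, the coefficients of the resulting expansion are integrals of polynomials against $e^{-H(s)/2\pi}$ over $\BR^n$. They do not depend on $\psi$.

For $\psi\le\psi_0$ and small $\tau$, the bound~\eqref{eq.bound} and Lemma~\ref{lem.pos}(b) show that $Z_{\nu,k}$ converges and that $e^{V/(\pi\tau)}(Z_{\nu,k}-Z^{\rho_0}_{\nu,k})=O(e^{-\varepsilon/|\tau|})$.
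\end{proof}

For larger $\tau$ the integral need not converge. We prove the following in Appendix~\ref{sec.cont}.

\begin{proposition}\label{prop.cont}
The function $Z_{\nu,k}$ extends meromorphically to $\BC'$.
\end{proposition}

\section{From the 3d-index to state integrals}

In this section we express $F$ by finitely many state integrals. We first split the integrand of~\eqref{eq.torus} into $\Sigma_\nu$ and a Fourier series. We then trade the Fourier series for a trigonometric polynomial, at the price of opening up the contour.

\subsection{Splitting the integrand}

\begin{lemma}\label{lem.split}
For $\tau\in\BH$ we have
\[
G(e^{-i\theta/\tau})=e^{\frac{i\theta}2-\frac{\pi i(1+\tau)}4}\,\ds(\theta)\,\widetilde G(\theta),
\qquad
\widetilde G(\theta)=\frac{(te^{2i\theta};t^2)_\infty}{(t^2e^{-2i\theta};t^2)_\infty}.
\]
\end{lemma}

\begin{proof}
Let $z=e^{-i\theta/\tau}$. Since $(qz^{-2};q)_\infty=(p/z;p)_\infty(-p/z;p)_\infty$, formula~\eqref{eq.sprod} gives
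\[
\frac{G(z)}{\ds(\theta)}=e^{\frac{\pi i}2B_\tau(\theta)}\frac{(e^{2i\theta};t)_\infty}{(z;p)_\infty(p/z;p)_\infty}.
\]
Apply~\eqref{eq.sprod} and the reflection formula in~\eqref{eq.sfun} with $2\tau$ in place of $\tau$. This gives
\[
(z;p)_\infty(p/z;p)_\infty=e^{\pi iB_{2\tau}(\theta)}(e^{2i\theta};t^2)_\infty(t^2e^{-2i\theta};t^2)_\infty .
\]
The lemma follows, because $\frac12B_\tau(\theta)-B_{2\tau}(\theta)=\frac\theta{2\pi}-\frac{1+\tau}4$.
\end{proof}

In~\eqref{eq.torus}, the sum $\sum_a\theta_a$ does not depend on $x$. Moreover, Jacobi's transformation formula gives $\vartheta=\sqrt{-i\tau}\,\sum_{j\in\BZ}t^{(2j+1)^2/8}$. Therefore
\begin{equation}\label{eq.split}
F^\nu=\tau^{N/2-n}\int_{\Theta^n}\Sigma_\nu(x)\,y(x)\,dx,\qquad
y=\kappa\,t^{\kappa'}\Big(\sum_{j\in\BZ}t^{j(j+1)/2}\Big)^N\prod_a\widetilde G(\theta_a),
\end{equation}
with constants $\kappa\in\BC$ and $\kappa'\in\BQ$. In each $x_j$, the function $y$ has period $\pi$ and the product $\Sigma_\nu y$ has period $2\pi\tau$. Fix an even integer $d>0$ that clears the denominators of $\nu$ and $\kappa'$ for all components. Then $y$ has period $d$ in $\tau$.

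For a Fourier series $f=\sum_{k\in\BZ^n}f_ke^{2ik\cdot x}$ put
\[
\|f\|_R=\sum_k|f_k|\,|t|^{-R(|k_1|+\dots+|k_n|)}.
\]
We take $R=2n+2$. Subtracting a large integer from every $\nu_a$, we may assume that $|e^{-2i\theta_a}|\le1$ on the region
\begin{equation}\label{eq.region}
|\Im x_j|\le\pi(R+1)\Im\tau\qquad(j=1,\dots,n).
\end{equation}
This choice of $\nu$ does not depend on $\tau$.

\begin{lemma}\label{lem.y}
The Fourier coefficients $y_k$ are holomorphic functions on $\BH$ of period $d$, and $\|y\|_R<\infty$. As $\tau\to0$ on the positive imaginary axis, $\|y\|_R=O(|\tau|^{-C})$.
\end{lemma}

\begin{proof}
The function $y$ is holomorphic on the region~\eqref{eq.region}. By Cauchy's estimates,
\[
\|y\|_R\le C(1-|t|)^{-n}\sup|y|,
\]
where the supremum is over that region. It remains to bound each factor $\widetilde G(\theta_a)$ there when $t=e^{-h}$ and $h\to0^+$.

Write $e^{2i\theta_a}=t^{-\beta}w$, where $|w|=1$ and $\beta\ge0$ is bounded. Remove a bounded number of bounded factors from the numerator of $\widetilde G$. What is left has modulus
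\[
\prod_{j\ge0}\frac{|1-t^{2j+2+\beta+\beta'}w|}{|1-t^{2j+2+\beta}w|}
\qquad\text{for some }0\le\beta'<2.
\]
The derivative of $s\mapsto\log|1-e^{-s}w|$ is at most $1/(e^s-1)$ in absolute value. The intervals between the two exponents in the successive factors are disjoint. So the logarithm of the product is at most $\int_{2h}^\infty ds/(e^s-1)=-\log(1-t^2)$.
\end{proof}

\subsection{A finite formula}

\begin{proposition}\label{prop.finite}
There are finitely many state integrals $Z_j=Z_{\nu^{(j)},k^{(j)}}$ and holomorphic functions $g_j$ on $\BH$ of period $d$ with the following properties.
\begin{itemize}
\item[(a)] On $\BH$ we have $F=\sum_jZ_j\,g_j$.
\item[(b)] As $\tau\to0$ on the positive imaginary axis,
\[
g_j=O(|\tau|^{-C})\qquad\text{and}\qquad F=\sum_jZ^{\rho_0}_j\,g_j+O(e^{-\varepsilon/|\tau|}).
\]
\end{itemize}
\end{proposition}

\begin{proof}
It suffices to treat one function $F^\nu$.

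\emph{Step 1: difference operators.} Let $\sigma_j$ be the translation $x_j\mapsto x_j+2\pi\tau$. Let $L$ be an integer that bounds the absolute values of the entries of $\ell$. Write $\Sigma_{(l)}=\Sigma_{\nu-lL(1,\dots,1)}$ for $l\ge0$. By~\eqref{eq.sfun},
\[
\frac{\ds(\theta+2\pi\tau)}{\ds(\theta)}=t^{1/2}+t^{-1/2}-t^{1/2}e^{2i\theta}-t^{-1/2}e^{-2i\theta}.
\]
It follows that $P_0=\Sigma_{(l)}/\Sigma_{(l+1)}$ and $P_j=\sigma_j\Sigma_{(l)}/\Sigma_{(l+1)}$ are Laurent polynomials in $e^{2ix_1},\dots,e^{2ix_n}$ and $t^{1/d}$. Put $\nabla_jf=P_0f-P_j\,\sigma_jf$, so that
\begin{equation}\label{eq.nabla}
(1-\sigma_j)(\Sigma_{(l)}f)=\Sigma_{(l+1)}\nabla_jf .
\end{equation}
We suppress the level $l$, which goes up by one each time an operator is applied. Then $\nabla_i\nabla_j=\nabla_j\nabla_i$, and $\nabla_jy=0$ at level $0$.

The translation $\sigma_j$ multiplies $f_k$ by $t^{2k_j}$. So $\nabla_j$ moves Fourier supports by a bounded distance. For $2\le R'\le R$ and bounded $\tau$, it satisfies $\|\nabla_jf\|_{R'-2}\le C\|f\|_{R'}$.

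\emph{Step 2: a trigonometric polynomial.} Let $\xi_1,\dots,\xi_n$ be anticommuting variables and put $\nabla=\sum_j\xi_j\nabla_j$, so that $\nabla^2=0$. Let $\Pi_j^+$ and $\Pi_j^-$ be the projections onto the Fourier modes with $k_j\ge0$ and $k_j<0$. Define
\[
\Omega_0=y,\qquad \Omega_l=\nabla\,\Pi_l^+\Omega_{l-1}\qquad(1\le l\le n).
\]
Every $\Omega_l$ is killed by $\nabla$. Hence we also have $\Omega_l=-\nabla\,\Pi_l^-\Omega_{l-1}$. On the Fourier support of $\Omega_l$, the first formula bounds $k_l$ from below and the second bounds it from above. By induction, $k_1,\dots,k_l$ are bounded on this support, independently of $\tau$.

Let $w_l$ be the coefficient of $\xi_l\cdots\xi_1$ in $\Omega_l$. Then $w_0=y$, and $w_n$ is a trigonometric polynomial. Its coefficients are $\BC[t^{\pm1/d}]$-linear combinations of finitely many $y_k$. They will be the functions $g_j$, and by Lemma~\ref{lem.y} they have the stated periodicity and growth.

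The two formulas for $\Omega_l$ give
\begin{equation}\label{eq.w}
\pm w_l=\nabla_l\,\Pi_l^\pm w_{l-1}+\sum_{j<l}\nabla_j\,\Pi_l^\pm f_{lj},
\end{equation}
where each $f_{lj}$ is, up to sign, a coefficient of $\Omega_{l-1}$.

\emph{Step 3: opening the contour.} Let $\tau$ be small, with $0<\psi\le\pi/2$, and let $\rho<\infty$. Put
\[
X_l=\int_{\Gamma_\rho^l\times\Theta^{n-l}}\Sigma_{(l)}\,w_l\,dx .
\]
Thus $\tau^{N/2-n}X_0=F^\nu$ and $\tau^{N/2-n}X_n=\sum_jZ_j^\rho g_j$. We compare $X_l$ with $X_{l-1}$.

For a function $f$ of one variable, Cauchy's theorem on a parallelogram gives
\begin{equation}\label{eq.cauchy}
\int_0^{\pm\rho\zeta}(1-\sigma)f=\int_\Theta f-\int_{\Theta\pm\rho\zeta}f,
\qquad
\int_{\Gamma_\rho}(1-\sigma)f=\int_{\Theta-\rho\zeta}f-\int_{\Theta+\rho\zeta}f .
\end{equation}
Write the integral over $x_l$ in $X_l$ as $\int_0^{\rho\zeta}-\int_0^{-\rho\zeta}$. In each half, substitute~\eqref{eq.w} with the corresponding sign and use~\eqref{eq.nabla}. Apply the first formula of~\eqref{eq.cauchy} in the variable $x_l$ to the term with $\nabla_l$. Apply the second in the variable $x_j$ to the term with $\nabla_j$.

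To justify this, let $f$ be a coefficient of $\Omega_{l-1}$. We evaluate $\Pi_l^\pm f$ only at points where
\[
x_j\in\Gamma_\rho+\Theta\quad(j<l),\qquad x_l\in[0,\pm\rho\zeta]+\Theta,\qquad x_j\in\Theta\quad(j>l).
\]
On its Fourier support, $k_1,\dots,k_{l-1}$ are bounded and $\pm k_l\ge0$. Since $\Im\zeta>0$, the series converges uniformly at these points, and
\[
|\Pi_l^\pm f|\le Ce^{C\rho}\|f\|_2\le Ce^{C\rho}\|y\|_R .
\]
The function $\Sigma_{(l-1)}$ is holomorphic there as well.

The two integrals over $x_l\in\Theta$ add up to $X_{l-1}$, because $\Pi^+_l+\Pi^-_l=1$. In every other term, some variable lies in $\Theta\pm\rho\zeta$. So~\eqref{eq.bound} gives
\begin{equation}\label{eq.error}
|X_n-X_0|\le Ce^{C\rho}\,\|y\|_R\,\big|e^{-V/(\pi\tau)}\big|\,
\exp\Big(-\frac1{\pi|\tau|}\min_{|s|=\rho}\varphi_\psi(s)\Big),
\end{equation}
with $C$ independent of $\rho$ and $\tau$.

\emph{Step 4: two choices of $\rho$.} Let $0<\psi\le\psi_0$ and fix a small $\tau$. By Lemma~\ref{lem.pos}(b), the right-hand side of~\eqref{eq.error} tends to $0$ as $\rho\to\infty$. This proves (a) on an open set, and hence on $\BH$ by Proposition~\ref{prop.cont}.

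Now let $\psi=\pi/2$ and $\rho=\rho_0$. Then $|e^{-V/(\pi\tau)}|=1$. By Lemmas~\ref{lem.pos}(a) and~\ref{lem.y}, the right-hand side of~\eqref{eq.error} is $O(e^{-\varepsilon/|\tau|})$. This proves (b).
\end{proof}

\section{The difference equation}

The formula of Proposition~\ref{prop.finite} depends on many choices. In this section we extract from it a statement about $F$ alone, and deduce the theorems of the introduction.

\subsection{Proof of Theorem~\ref{thm.datum}}

For $k\ge0$ let $\M_k$ be the field of meromorphic functions on $\BC\setminus(-\infty,-k]$. Let $\mathcal P$ be the field of meromorphic functions on $\BC$ of period $d$. We view
\[
\M_0\supset\M_1\supset\dots\supset\mathcal P
\]
as fields of functions on $\BH$. The substitution $\tau\mapsto\tau+1$ maps $\M_k$ onto $\M_{k+1}$. Every element of $\M_1$ has a convergent Laurent expansion at $\tau=0$.

\begin{lemma}\label{lem.indep}
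Functions on $\BH$ of period $d$ that are linearly independent over $\mathcal P$ are linearly independent over $\M_0$.
\end{lemma}

\begin{proof}
Otherwise, take a shortest relation over $\M_0$ and scale one coefficient to $1$. Subtracting its translate by $d$ gives a shorter relation, which must be trivial. So all coefficients have period $d$. They therefore extend to $\BC$ and lie in $\mathcal P$, a contradiction.
\end{proof}

Consider the $\mathcal P$-span of the finitely many functions $g_j(\tau+k)$, $k\in\BZ$. Choose a basis $e_1,\dots,e_s$ from among them, in such a way that $e_1,\dots,e_{s_0}$ are some of the $g_j$ and span all the $g_j$. By Lemma~\ref{lem.indep}, the $e_l$ are linearly independent over $\M_0$.

Write $F_k(\tau)=F(\tau+k)$. By Propositions~\ref{prop.cont} and~\ref{prop.finite}(a),
\begin{equation}\label{eq.coord}
F_k=\sum_{l=1}^sA_{kl}\,e_l,\qquad A_{kl}\in\M_k\qquad(k\ge0).
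\end{equation}
For $k=0$ we can be more precise. Write $g_j=\sum_{l\le s_0}b_{jl}e_l$ with $b_{jl}\in\mathcal P$. Then $A_{0l}=0$ for $l>s_0$, and for $l\le s_0$ Proposition~\ref{prop.asy} gives
\[
A_{0l}=\sum_jb_{jl}Z_j\sim e^{-V/(\pi\tau)}\hat A_l,
\qquad \hat A_l=\sum_jb_{jl}\hat Z_j\qquad(0\le\psi\le\psi_0).
\]

\begin{lemma}\label{lem.nonzero}
At least one of the series $\hat A_l$ is nonzero.
\end{lemma}

\begin{proof}
Suppose that they all vanish, and let $\tau\to0$ on the positive imaginary axis. By the first expansion in Proposition~\ref{prop.asy}, each sum $\sum_jb_{jl}Z_j^{\rho_0}$ is smaller than every power of $|\tau|$. By Proposition~\ref{prop.finite}(b), the functions $e_1,\dots,e_{s_0}$ grow at most polynomially, and
\[
F=\sum_{l\le s_0}\Big(\sum_jb_{jl}Z_j^{\rho_0}\Big)e_l+O(e^{-\varepsilon/|\tau|}).
\]
So $F\to0$, which contradicts~\eqref{eq.one}.
\end{proof}

We now construct the equation. By~\eqref{eq.coord}, the functions $F_0,\dots,F_s$ are linearly dependent over $\M_0$. Let $K\subset\BN$ be any minimal set such that the $F_k$ with $k\in K$ are dependent, and let $k_0=\min K$. The coordinates of these functions lie in $\M_{k_0}$, so they satisfy a relation over $\M_{k_0}$. By minimality, all its coefficients are nonzero. Translating it by $-k_0$ gives an equation~\eqref{eq.diff} of order $\max K-k_0$. This order is positive because $F\ne0$.

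Let $m$ be the least order of an equation~\eqref{eq.diff}. The functions $F_1,\dots,F_m$ are linearly independent over $\M_0$, since otherwise the previous paragraph would give an equation of smaller order. Hence the equation of order $m$ is unique, and the matrix $(A_{kl})_{1\le k\le m,\,1\le l\le s}$ has rank $m$. Comparing coordinates in~\eqref{eq.diff} gives
\begin{equation}\label{eq.cA}
A_{0l}=\sum_{k=1}^mc_kA_{kl}\qquad(1\le l\le s).
\end{equation}
This matrix has entries in $\M_1$, so it has a right inverse over $\M_1$. Thus each $c_k$ is a linear combination of the $A_{0l}$ with coefficients that are meromorphic at $0$. It follows that $c_k\sim e^{-V/(\pi\tau)}\hat c_k$ for $0\le\psi\le\psi_0$. By~\eqref{eq.cA} and Lemma~\ref{lem.nonzero}, the $\hat c_k$ are not all zero. \qed

\subsection{The volume}\label{sub.geom}

We return to a geometric triangulation $\T$ of $M$. The following computation is the basis of the theory of Casson and Rivin; see~\cite{FG}. Consider a solution of the edge equations close to the complete one. Let $z\in\BH^{3N}$ list the three shapes $z_j$, $1/(1-z_j)$, $1-1/z_j$ of each tetrahedron. Put $\alpha=\arg z$ and $w=(\log\sin\alpha_a)_a$. Then
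\[
\alpha\cdot\Delta_j=\pi,\qquad\alpha\cdot E_i=2\pi,\qquad
u_k=C_{\mu_k}\cdot\log z,\qquad v_k=C_{\lambda_k}\cdot\log z .
\]
The law of sines says that $\log|z|=Dw$. Hence $\omega(E_i,w)=0$, $\omega(C_{\mu_k},w)=\Re u_k$ and $\omega(C_{\lambda_k},w)=\Re v_k$. By the two facts in Section~\ref{sub.def},
\begin{equation}\label{eq.crit}
w\equiv\frac12\sum_{k=1}^r\big((\Re v_k)\,C_{\mu_k}-(\Re u_k)\,C_{\lambda_k}\big)
\pmod{(\BE+\BD)\otimes\BR}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm.1}]
At the complete structure, $u=v=0$. So $(\BE+\BD,\alpha)$ is an angle datum by~\eqref{eq.crit}, and its volume is $\Vol(M)$. Since $\alpha\cdot S=-\pi\chi(S)$ for $S\in\BE+\BD$, its index is $I_\T$. Now apply Theorem~\ref{thm.datum}.
\end{proof}

\subsection{Insertion of peripheral classes}

\begin{proof}[Proof of Theorem~\ref{thm.2}]
By~\cite{Th,NZ}, the solutions of the edge equations near the complete one form a complex manifold with coordinates $u_1,\dots,u_r$. On it we have $v_k=\tau_ku_k+O(|u|^2)$, where $\tau_k\notin\BR$ is the shape of the $k$-th cusp. So $\Im u_k$ and $\Im v_k$ are real coordinates on this manifold near the complete structure.

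Thus every small class $\eta\in H^1(\partial M;\BR)$ determines a solution with $\Im u_k=\pi\eta(\mu_k)$ and $\Im v_k=\pi\eta(\lambda_k)$. Let $\alpha_\eta$ be its vector of angles, and let $V(\eta)$ be its volume.

Let $\Lambda$ be the direct sum of $\BE+\BD$ and the lattice of the vectors $C_\gamma$. If $\eta$ is rational, then $(\Lambda,\alpha_\eta)$ is an angle datum by~\eqref{eq.crit}. Its index is
\[
\sum_\gamma(-p)^{\eta(\gamma)}\,I^\gamma_\T(q).
\]
By Theorem~\ref{thm.datum}, the series $I^\gamma_\T$ determine $V(\eta)$ for all small rational $\eta$. By continuity, they determine the germ of $V$ at $0$.

Finally, \eqref{eq.crit} gives
\[
dV=-w\cdot d\alpha=\frac12\sum_{k=1}^r\big(\Re u_k\;d\Im v_k-\Re v_k\;d\Im u_k\big).
\]
So the germ of $V$ determines the real parts of $u$ and $v$ as functions of their imaginary parts. That is, it determines $\mathcal X_M$. The cusp shapes and the Neumann--Zagier potential are defined in terms of $\mathcal X_M$. For $r=1$, the geometric component of the $A$-polynomial is the Zariski closure of $\exp\mathcal X_M$.
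\end{proof}

\subsection{Growth near roots of unity}

\begin{proof}[Proof of Theorem~\ref{thm.3}]
Fix $k_0\ge0$. The translates of~\eqref{eq.diff} by $1,\dots,k_0$ have coefficients in $\M_1$. Use them to eliminate $F_1,\dots,F_{k_0}$ from~\eqref{eq.diff}. By Theorem~\ref{thm.datum}, we obtain
\[
F(\tau)=\sum_{k=k_0+1}^{k_0+m}c'_k(\tau)F(k+\tau),
\qquad |c'_k(\tau)|\le|\tau|^{-C}\big|e^{-\Vol(M)/(\pi\tau)}\big|
\]
for small $\tau$ with $0<\arg\tau\le\psi_0$. Along a ray, the left-hand side tends to $1$ by~\eqref{eq.one}. Hence
\[
\max_{k_0<k\le k_0+m}|F(k+\tau)|\ge\frac{|\tau|^C}{2m}\big|e^{\Vol(M)/(\pi\tau)}\big|
\]
for small $\tau$ on the ray. This proves the first assertion.

In particular, $I_\T$ is not a rational function of $q^{1/2}$. It is a power series in $q^{1/2}$ with integer coefficients that converges in the unit disk. By the P\'olya--Carlson theorem~\cite{Ca}, such a series is either rational or has the unit circle as a natural boundary.
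\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop.cont}}\label{sec.cont}

We let the parameters of the integral vary freely. For small $b$ we continue it in these parameters by recurrences, and then we pass to all $b$ by an argument of Hartogs type.

\subsection{A family of integrals}

Let $\Re b>0$ and $Q=b+b^{-1}$. For $w=(u,v)\in\BC^{3N}\times\BC^n$ put
\[
\Psi(w,b)=\int_{\BR^n}h(s)\,ds,\qquad h(s)=e^{\pi v\cdot s}\prod_aS_b\big(u_a+i\ell_a(s)\big).
\]
The asymptotics of the double sine function~\cite{Ru,Na} give
\[
|S_b(u+is)|\le Ce^{-\pi|s|\Re(Q/2-u)}\qquad(s\in\BR),
\]
locally uniformly for $\Re u>0$ and $\Re b>0$. So $\Psi$ is holomorphic on the open set $\mathcal D$ defined by
\[
\Re u_a>0\ \text{ for all }a,\qquad
\sum_a\Re\Big(\frac Q2-u_a\Big)|\ell_a(s)|>\Re v\cdot s\ \text{ for all }s\ne0 .
\]
The fibre of $\mathcal D$ over $b$ is convex. It contains the point $w_0(b)$ with all $u_a=Q/4$ and $v=0$.

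The substitution $x=i\pi bs$ gives
\[
Z_{\nu,k}(b^2)=b^{N-2n}(i\pi b)^n\,\Psi\Big(\frac\alpha{\pi b}+2b\nu,\,-2bk,\,b\Big).
\]
By~\eqref{eq.lin}, the argument of $\Psi$ lies in $\mathcal D$ for small $b$ with $|\arg b|\le\pi/4$. We will show that $\Psi$ extends meromorphically to $\BC^{3N+n}\times\{\Re b>0\}$. The curve traced by the argument is then not contained in the polar set of $\Psi$. So the restriction of $\Psi$ to this curve is meromorphic for $\Re b>0$, which is the proposition.

\subsection{Recurrences}

We use the counting argument of Wilf--Zeilberger~\cite{WZ}. Let $T$ be the translation by $b$ of one coordinate of $w$. For an integer $J$, consider the $(J+1)^{n+1}$ functions
\[
h_{j,\mu}(s)=e^{i\pi bv\cdot\mu}\,(T^jh)(s-ib\mu),\qquad 0\le j\le J,\quad\mu\in\{0,\dots,J\}^n .
\]
We have $S_b(u+b)=2\sin(\pi bu)S_b(u)$. Hence, for a suitable integer $L$ independent of $J$, every $h_{j,\mu}$ is the product of the fixed function
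\[
e^{\pi v\cdot s}\prod_aS_b\big(u_a-LJb+i\ell_a(s)\big)
\]
and a Laurent polynomial of degree $O(J)$ in $e^{\pi bs_1},\dots,e^{\pi bs_n}$. The coefficients of this polynomial are entire functions of $(u,b)$ and do not depend on $v$. Only $O(J^n)$ monomials occur. So for large $J$ there is a nontrivial relation $\sum_{j,\mu}r_{j,\mu}(u,b)\,h_{j,\mu}=0$ with entire coefficients.

Let $U_0$ be a small closed disk around a small positive number, so that $\Re Q$ is large and $J|b|<1$ on $U_0$. Suppose that $b\in U_0$ and that the coordinates of $\Re(w-w_0(b))$ lie in $(-1,1)$. Then all the translations above stay well inside $\mathcal D$. We may integrate the relation and move each contour back to $\BR^n$. This gives
\begin{equation}\label{eq.rec}
\sum_{j=0}^JR_j\,T^j\Psi=0,\qquad R_j(w,b)=\sum_\mu r_{j,\mu}(u,b)\,e^{i\pi bv\cdot\mu}.
\end{equation}
The entire functions $R_j$ are not all zero, because the exponentials are linearly independent functions of $v$.

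There is such a recurrence for each coordinate of $w$. Solving~\eqref{eq.rec} for its first or its last nonzero term widens the range of the real part of that coordinate by $\Re b$, at the cost of an entire denominator. The recurrences persist by analytic continuation, so we can repeat this step. Hence for every $\rho>0$ there is an entire function $P_\rho\not\equiv0$ such that $P_\rho\Psi$ extends holomorphically to
\[
|w-w_0(b)|\le\rho,\qquad b\in U_0 ,
\]
where $|\cdot|$ is the maximum norm.

\subsection{Continuation in $b$}

Let $U\supset U_0$ be an open disk with compact closure in $\{\Re b>0\}$, and let $U'$ be a disk with compact closure in $U$. There is $\delta>0$ such that $\Psi$ is holomorphic and bounded for $|w-w_0(b)|\le\delta$ and $b\in U$. For $\rho>\delta$, expand
\[
P_\rho\Psi=\sum_{\beta\in\BN^{3N+n}}f_\beta(b)\,(w-w_0(b))^\beta ,
\]
and write $|\beta|$ for the total degree. The $f_\beta$ are holomorphic on $U$. Cauchy's estimates give $|f_\beta|\le C_\rho\,\delta^{-|\beta|}$ on $U$ and $|f_\beta|\le C_\rho\,\rho^{-|\beta|}$ on $U_0$.

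By the two-constants theorem, there is $\lambda\in(0,1)$, depending only on $U_0$, $U'$ and $U$, such that
\[
|f_\beta|\le C_\rho\,(\delta^{1-\lambda}\rho^\lambda)^{-|\beta|}\qquad\text{on }U'.
\]
So $\Psi$ extends meromorphically to the set where $|w-w_0(b)|<\delta^{1-\lambda}\rho^\lambda$ and $b\in U'$. The extension agrees with $\Psi$ on $\mathcal D$, because the fibres of $\mathcal D$ are convex. Since $\rho$ is arbitrary and the disks $U'$ exhaust the half-plane, $\Psi$ is meromorphic on $\BC^{3N+n}\times\{\Re b>0\}$. \qed

\end{document}
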